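\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}\newcommand{\Y}{\mathbb Y}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}\newcommand{\HH}{\mathcal H}\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}\newcommand{\Sc}{\mathcal S}\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathsf g}\newcommand{\im}{{\rm i}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
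\title{On orbital instability of the vortices of the cubic--quintic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the vortices of the cubic--quintic nonlinear Schr\"odinger equation in the plane are orbitally unstable, although spectrally stable, for every charge and for all frequencies near the limiting one outside a closed countable set. The result is unconditional. The Fermi golden rule, whose order tends to infinity in this limit, is verified by analytic continuation across the threshold of the continuous spectrum.
\end{abstract}

\section{Introduction}

The subject of this paper is the cubic--quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\im u_t=-\Delta u-4|u|^2u+3|u|^4u,\qquad (t,x)\in\R\times\R^2,
\end{equation}
which is globally well posed in $H^1$ and in $H^2$. Passing to $\frac{\sqrt3}{2}u(\frac{3}{16}t,\frac{\sqrt3}{4}x)$ gives the usual nonlinearity $-|u|^2u+|u|^4u$ and multiplies frequencies by $3/16$. By a \emph{vortex} of charge $m\ge1$ we mean a solution
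\[
u=e^{\im\omega t}\phi,\qquad \phi=e^{\im m\theta}f(r)\in H^1,\qquad f(r)>0\text{ for }r>0,
\]
where $(r,\theta)$ are polar coordinates. Vortices exist for all $m$ and all $\omega\in(0,1)$, see \cite{IW}. A vortex is \emph{spectrally stable} if the generator of the linearized flow has purely imaginary spectrum.

\begin{definition}[Orbital stability]
Let $\OO=\{e^{\im\vartheta}\phi(\cdot-y):\vartheta\in\R,\ y\in\R^2\}$. The vortex is \emph{orbitally stable} if $\sup_{t\ge0}\dist_{H^1}(u(t),\OO)\to0$ as $u(0)\to\phi$ in $H^1$.
\end{definition}

For pure powers, instability of vortices has been obtained from unstable eigenvalues, see \cite{Mz}. The vortices of \eqref{NLS} behave differently. For $\omega$ near $1$ they look stable in simulations \cite{QM}, and Pego and Warchall \cite{PW} found numerically that they are spectrally stable for $m\le5$. They left open whether these waves are stable, or are slowly destroyed by a resonance between localized modes and radiation.

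Cuccagna \cite{Cu} identified a mechanism for the second possibility. An internal mode of negative Krein signature grows when it radiates according to the nonlinear Fermi golden rule (FGR) of \cite{Si,BP,SW}. Numerical evidence in related models is in \cite{KPS}. The closest work to ours is by Cuccagna and Maeda \cite{CM1}. They prove instability of vortices when a potential is added to break translation invariance. They assume the FGR, nonresonance, and the absence of embedded eigenvalues and threshold resonances, and they infer the existence of a negative mode from the numerics in \cite{PW}.

Such hypotheses have since been verified in some other problems: see \cite{Ma,LPPSS} for second order FGRs, and \cite{K} for embedded eigenvalues at pure power ground states. To our knowledge the question of \cite{PW} has not been decided for any spectrally stable vortex of \eqref{NLS}. Since the equation is fixed, it cannot be decided by perturbing the nonlinearity or a potential. Our main result is the following.

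\begin{theorem}\label{main}
For every $m\ge1$ there are $\omega_m<1$ and a countable, relatively closed set $\mathcal E_m\subset(\omega_m,1)$ such that every vortex of charge $m$ and frequency $\omega\in(\omega_m,1)\setminus\mathcal E_m$ is spectrally stable and orbitally unstable.

More precisely, the vortex has an internal mode of negative Krein signature with frequency $\lambda=8m(1-\omega)^2(1+o(1))$. Let $N=\lceil\omega/\lambda\rceil$. There are $c,C>0$ such that for every small $\delta>0$ there are a solution $u$ and a time $T_\delta$ with
\begin{equation}\label{escape}
\|u(0)-\phi\|_{H^2}\le C\delta,\qquad \dist_{L^2}(u(T_\delta),\OO)\ge c,\qquad c\le\delta^{2N-2}T_\delta\le C.
\end{equation}
\end{theorem}

In Section \ref{hyp} we state three hypotheses. They say that there is exactly one negative mode (H1), that a nonresonance condition holds (H2), and that one FGR coefficient is nonzero (H3). Theorem \ref{main} is the combination of the next two results.

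\begin{theorem}\label{dyn}
A vortex which satisfies (H1)--(H3) is spectrally stable and admits solutions as in \eqref{escape}.
\end{theorem}

\begin{theorem}\label{ver}
For every $m\ge1$, all vortices with $\omega$ close to $1$ satisfy (H1), with $\lambda=8m(1-\omega)^2(1+o(1))$. They satisfy (H2) and (H3) if $\omega$ lies outside a countable, relatively closed set.
\end{theorem}

\begin{remark}
The number $\omega_m$ is not explicit, so we do not claim to cover the whole stability interval found in \cite{PW}. We do not know whether $\mathcal E_m$ can be taken empty.
\end{remark}

We now describe the ideas informally. For $\omega$ near $1$ the vortex is a drop of liquid of radius $R\approx\frac{1}{2(1-\omega)}$ with a hole at its center. If the hole is displaced, its image in the boundary makes it precess at the rate $\lambda\approx2m/R^2$. This is the negative mode. Let $z$ be its amplitude. The nonlinearity generates harmonics $z^n\xi_n$ of frequency $n\lambda$, and the first one that can radiate has $n=N$. This leads to
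\[
\frac{d}{dt}|z|^2\approx2N\Gamma|z|^{2N},
\]
where $\Gamma\ge0$ is the flux carried by $\xi_N$.

The main difficulty is to prove $\Gamma\neq0$. The order $N$ is of size $R^2$, so $\Gamma$ is out of reach of an expansion in $1/R$. We therefore keep $N$ fixed and continue analytically in $\omega$, past the threshold $N\lambda=\omega$ and up to $\omega=1$. The outgoing wave of $\xi_N$ then turns into an exponential tail. In the limit this tail is determined by the shape of the drop, which follows from the laws of Bernoulli and Laplace. Its normalized amplitude is the $N$th Taylor coefficient of
\begin{equation}\label{gen}
\mathsf T(w)=e^{m^2(2+w)}(1-w)^{2m^2/w-m}.
\end{equation}
This function has a logarithmic singularity at $w=1$, so all its coefficients of high order are nonzero.

For Theorem \ref{dyn} we must handle translations in dimension two, a large number of positive modes whose FGR we do not know, and possibly embedded eigenvalues and threshold resonances. We do not analyze all solutions near the vortex. We excite the negative mode slowly, and prove that the time frequencies of the resulting solution stay near $\lambda\Z$ to all orders.

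Section \ref{hyp} contains the hypotheses and reduces Theorem \ref{dyn} to Proposition \ref{boot}, which is proved in Sections \ref{mod}--\ref{pf}. In Section \ref{cq} we verify (H1), and in Section \ref{fgr} we verify (H2) and (H3). The Appendix proves a positivity property of the vortex core.

\section{Hypotheses and statements}\label{hyp}

Set $U=(e^{-\im\omega t}u,e^{\im\omega t}\bar u)$, $\Phi=(\phi,\bar\phi)$, $D=\im\partial_t$, $\sigma_3=\operatorname{diag}(1,-1)$ and $\kappa=\sqrt\omega$. Then \eqref{NLS} reads $(D-\A)U=\sigma_3\N(U)$, where
\[
\A=\sigma_3(-\Delta+\omega),\qquad \N(u,v)=(-4uv+3u^2v^2)(u,v).
\]
We have $\mathcal CU=U$ for $\mathcal C(u,v)=(\bar v,\bar u)$, and for such $U$ the matrix $\N'(U)$ is Hermitian. The linearization is
\[
\HH=\sigma_3H,\qquad H=-\Delta+\omega+V,\qquad V=\N'(\Phi).
\]
It anticommutes with $\mathcal C$. The product $\langle\cdot,\cdot\rangle$ of $L^2(\R^2,\C^2)$ is linear in its first argument. We also write $\OO$ for the orbit of $\Phi$.

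\begin{itemize}
\item[(H1)] The vortex lies on a smooth branch with $\partial_\omega\|\phi\|_{L^2}\ne0$. There are $\lambda\in(0,\omega)$ and $\xi$ with $\HH\xi=\lambda\xi$ and $\langle\sigma_3\xi,\xi\rangle=-1$. Moreover $\langle H\eta,\eta\rangle\gtrsim\|\eta\|_{H^1}^2$ on the $\sigma_3$-orthogonal complement $\mathcal Y$ of the eight vectors $\sigma_3\Phi$, $\partial_\omega\Phi$, $\partial_{x_j}\Phi$, $x_j\sigma_3\Phi$, $\xi$, $\mathcal C\xi$.
\end{itemize}
The space $\mathcal Y$ is an invariant complement of these vectors, and on it $\HH$ is self-adjoint for $\langle H\cdot,\cdot\rangle$. Hence $\HH$ has real spectrum, which is spectral stability. Its generalized kernel is spanned by the first six vectors, on which $\HH^2=0$. Interpolating between $H^1$ and $H^3$,
\begin{equation}\label{group}
\|e^{-\im t\HH}\|_{H^2\to H^2}\lesssim\langle t\rangle .
\end{equation}

Let $\varpi=e^{-\kappa\langle x\rangle/2}$ and $\B(e)=\varpi(e+\im0-\A)^{-1}\sigma_3V\varpi^{-1}$. By the classical estimates for the free resolvent \cite{Ag,JK}, $\B(e)$ is compact on $H^2$ and analytic for real $e\ne\pm\omega$. At infinity it is $O(|e|^{-1/2})$, together with all its derivatives. A null vector of $1-\B(e)$ gives an outgoing solution of $\HH\eta=e\eta$. The flux of $\eta$ vanishes because $V$ is Hermitian, so $\eta$ is an eigenfunction. Thus $1-\B(e)$ is invertible exactly when $e$ is not an eigenvalue, and
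\[
\Sigma=\{\omega\}\cup\{e>0:\ e\ne\lambda\text{ is an eigenvalue of }\HH\}
\]
is a countable compact subset of $(0,\infty)$.

\begin{itemize}
\item[(H2)] $(\Sigma+\Sigma)\cap\lambda\Z=\emptyset$.
\end{itemize}
Then $\Sigma$, $-\Sigma$ and $\{0\}$ are pairwise disjoint modulo $\lambda$. In particular $(N-1)\lambda<\omega<N\lambda$. Set $\xi_0=\Phi$, $\xi_1=\xi$ and, for $2\le n\le N$,
\begin{equation}\label{rec}
G_n=[z^n]\,\N\Big(\sum_{l<n}z^l\xi_l\Big),\qquad \xi_n=(n\lambda+\im0-\HH)^{-1}\sigma_3G_n,
\end{equation}
where $[z^n]$ denotes the coefficient of $z^n$. Expansions of this kind appear in \cite{G,CM2}. By induction, for $n<N$ the first component of $\xi_n$ decays exponentially, and the second is $O(e^{-\kappa'r})$ for all $\kappa'<\kappa$. Every monomial of $\N$ contains both components, so $e^{\kappa\langle x\rangle}G_N\in H^2$.

\begin{itemize}
\item[(H3)] $\Gamma:=-\Im\langle\xi_N,G_N\rangle\ne0$.
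\end{itemize}
By Green's formula $\Gamma$ is the outward flux of $\xi_N$. So $\Gamma\ge0$, with equality exactly when $\xi_N$ carries no outgoing wave.

We now assume (H1)--(H3) and define the unstable solution. Let $a_0$ be smooth and real, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Set $a(t)=a_0(\delta^{1/4}t)$ and $\Xi=e^{-\im\lambda t}\xi+e^{\im\lambda t}\mathcal C\xi$. Let $U$ solve
\begin{equation}\label{forced}
(D-\A)U=\sigma_3\N(U)+F,\qquad F=\im\delta\dot a\,\Xi,\qquad U=\Phi\ \text{ for }t\le-2\delta^{-1/4}.
\end{equation}
For $t\ge0$ this gives a solution of \eqref{NLS}.

Let $\D h(t)=h(t)-h(t-2\pi/\lambda)$. By the Leibniz rule for differences,
\begin{equation}\label{diff}
(D-\A-\sigma_3W^{(k)})\D^kU=P^{(k)}+\D^kF .
\end{equation}
Here $W^{(k)}$ is $\N'(U)$ with some factors delayed by at most $k$ periods. The term $P^{(k)}$ is a sum of products of three or five delayed factors $\D^{k_i}U$, with $\sum k_i=k$ and $k_i<k$. From \eqref{group}, Duhamel's formula and induction on $k$ we get, for $t\le\delta^{-1/4}$,
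\begin{equation}\label{start}
\|U-\Phi-\delta a\Xi\|_{H^2}\lesssim\delta^{3/2},\qquad \|\D^kU\|_{H^2}\lesssim_k\delta^{(k+3)/4}\quad(k\ge1).
\end{equation}

We say that $e^{-\im et}$ has frequency $e$. A \emph{filter} is an operator $\psi(D)$, where $\psi$ is the sum of a smooth $\lambda$-periodic function and a function in $C_c^\infty(\R)$. It is the convolution in time with a measure all of whose moments are finite. Fix a real even $\chi\in C_c^\infty$, equal to $1$ near $0$, such that the supports of the $\chi(\cdot-n\lambda)$ are disjoint and avoid $\pm\Sigma$. For a function $h$ of time we write
\[
h_n=\chi(D-n\lambda)h,\qquad h_{<n}=\sum_{|l|<n}h_l,\qquad h_{\ge n}=h-h_{<n}.
\]
The quantity that will grow is
\[
I(t)=-\frac12\sum_{|n|<N}n\langle\sigma_3U_n,U_n\rangle .
\]
It is well defined by conservation of mass, and $I(0)=\delta^2(1+o(1))$ by \eqref{start}. Set
\[
\epsilon(t)=I(t)^{1/2}\quad(t\ge0),\qquad \epsilon(t)=(I(0)^{1-N}+|t|)^{-1/(2N-2)}\quad(t\le0).
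\]
We consider the following properties of a time $t_*\ge0$:
\begin{align}
&N\Gamma I^N\le\dot I\le4N\Gamma I^N &&\text{for }0<t<t_*,\label{B1}\\
&\dist_{H^2}(U,\OO)\le\epsilon^{3/4} &&\text{for }t\le t_*,\label{B2}\\
&\|\D^kU\|_{H^2}\le\epsilon^{k/30} &&\text{for }t\le t_*,\ 1\le k\le600N.\label{B3}
\end{align}

\begin{proposition}\label{boot}
There are $\epsilon_0,c>0$, independent of $\delta$ and $t_*$, with the following property. If \eqref{B1}--\eqref{B3} hold for $t_*$ and $\epsilon(t_*)\le\epsilon_0$, then they hold for $t_*+1$, and $\dist_{L^2}(U(t_*),\OO)\ge c\,\epsilon(t_*)$.
\end{proposition}

\noindent\emph{Proposition \ref{boot} implies Theorem \ref{dyn}.} By \eqref{start} the three properties hold for $t_*=0$. They persist until the time $T_\delta$ at which $\epsilon=\epsilon_0$, and \eqref{B1} gives $T_\delta\sim\delta^{2-2N}$. \qed

\section{Modulation and linear estimates}\label{mod}

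In this section and the next we assume the hypotheses of Proposition \ref{boot}. Constants do not depend on $\delta$, $t_*$ or the small number $\epsilon_0$. We redefine $\epsilon(t)=\epsilon(t_*)$ for $t\ge t_*$ and set $\tau=\epsilon(t_*)^{-1/200}$.

Linearize at the point of $\OO$ nearest to $U(t_*)$. By \eqref{group}, \eqref{diff} and induction on $k\le600N$, on $[t_*,t_*+\tau]$ we have
\begin{equation}\label{ext}
\dist_{H^2}(U,\OO)\lesssim\tau\epsilon^{3/4}\le\epsilon^{2/3},\qquad
\|\D^kU\|_{H^2}\lesssim\tau^{3k-2}\epsilon^{k/30}\le\epsilon^{k/60}.
\end{equation}

\begin{definition}[Orders]
We write $h=O_E(\alpha)$ if for all $\alpha'<\alpha$ and $\vartheta<1$ there is $C$ such that $\|h(t)\|_E\le C\epsilon(t)^{\alpha'}$ for $t\le t_*+\vartheta\tau$. Until the end of Section \ref{pf} we omit $E$ when it is $H^2$ or $\C$, and the symbol $O$ has only this meaning.
\end{definition}

By \eqref{B1} we have $\epsilon(s)^{2-2N}-\epsilon(t)^{2-2N}\sim t-s$ for $s\le t\le t_*$. In particular $\epsilon(s)\lesssim\epsilon(t)\langle t-s\rangle$ for all $s,t$. We replace $U(t)$ by $U(t_*+\tau)$ for $t\ge t_*+\tau$. Late times influence earlier ones only through the tails of the filters, which contribute $O(\infty)$ once $\vartheta$ is decreased. So filters preserve orders, the filtered equations remain valid up to $O(\infty)$, and $I$ and $\dot I$ change by $O(\infty)$. We omit such errors.

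Let $\X=H^2+W^{2,\infty}$ and $\Y=H^2\cap W^{2,1}$. Then
\begin{equation}\label{alg}
H^2\cdot H^2\subset\Y,\qquad \X\cdot H^2\subset H^2,\qquad \X\cdot\Y\subset\Y,
\end{equation}
and $\|e^{-\im t\A}\|_{\Y\to\X}\lesssim\langle t\rangle^{-1}$. Let $\G g=-\im\int_{-\infty}^te^{-\im(t-s)\A}g(s)\,ds$. If $g=O_\Y(\alpha)$, then
\begin{equation}\label{duh}
\G g=O_\X(\alpha)\ \text{ if }\alpha>0,\qquad \G g=O(\alpha-N+1)\ \text{ if }\alpha>N-1.
\end{equation}
The first bound holds because the time integral costs only a factor $|\log\epsilon|$. For the second, use
\[
\|\G g(t)\|_{H^2}^2\lesssim\iint_{s,s'<t}\frac{\|g(s)\|_\Y\|g(s')\|_\Y}{\langle s-s'\rangle}\,ds\,ds',\qquad
\int_{-\infty}^t\epsilon^\beta\lesssim\epsilon(t)^{\beta-2N+2}\quad(\beta>2N-2).
\]

At consecutive integer times, the points of $\OO$ nearest to $U$ differ by $O(2/3)$. Interpolating, we obtain a smooth path $\g_t$ of symmetries, each a phase rotation and a translation by $y(t)$. Their parameters have derivative $O(2/3)$, and
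\[
U=\Phi^t+\eta,\qquad \Phi^t=\g_t\Phi,\qquad \eta=O(2/3).
\]
Let $V^t$ and $\HH^t$ be the potential and the linearization at $\Phi^t$. The commutator of $V^t$ with a filter maps $O_\X(\alpha)$ to $O_\Y(\alpha+2/3)$.

For $\psi\in C_c^\infty$ we define $\psi(\HH)$ by Fourier inversion, using \eqref{group}. Write Duhamel's formula for $\HH^{t_0}$ starting at $t_0$, apply $\psi(D)$ and evaluate at $t_0$. This shows that, if $h=O(\alpha)$ and $(D-\HH^t)h=O(\beta)$ with $\beta\le\alpha+1/4$, then
\begin{equation}\label{freeze}
\psi(D)h=\psi(\HH^t)h+O(\beta).
\end{equation}

\begin{lemma}\label{low}
Let $z=-\langle\sigma_3U_1,\g_t\xi\rangle$. Then $z=O(1)$ and
\[
U_1=z\g_t\xi+O(5/4),\qquad Dz=\lambda z+O(5/4),\qquad \dist_{H^2}(U_0,\OO)=O(5/4).
\]
For $t\ge0$ we have $|z|=\epsilon+O(6/5)$ and $I=|z|^2+O(5/2)$. Finally, $\dist_{L^2}(U(t_*),\OO)\gtrsim\epsilon(t_*)$.
\end{lemma}

\begin{proof}
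The forcing is $O(5/4)$, and terms quadratic in $\eta$ are $O(4/3)$. So for $|t-t_0|\le\epsilon(t_0)^{-1/300}$,
\[
\|U(t)-\Phi^{t_0}-e^{-\im(t-t_0)\HH^{t_0}}\eta(t_0)\|_{H^2}\lesssim\epsilon(t_0)^{5/4}\langle t-t_0\rangle^4 .
\]
The operator $\chi(\HH-n\lambda)$ is the Riesz projection for $n=0,\pm1$, and it vanishes for $2\le|n|<N$. Filtering gives the formulas for $U_1$, $Dz$ and $I$, and also $z=-\langle\sigma_3\eta,\g_t\xi\rangle+O(5/4)$. The size of $z$ follows from \eqref{start} for $t\le0$, from $I=\epsilon^2$ on $[0,t_*]$, and from the equation for $z$ afterwards.

The mass and momentum of $U$ differ from those of $\Phi$ by $O(3/2)$, by \eqref{start} and the conservation laws. Hence the $\sigma_3$-products of $\eta$ with $\sigma_3\Phi^t$ and $\nabla\Phi^t$ are $O(4/3)$. This means that $\chi(\HH^t)\eta$ is tangent to $\OO$ up to $O(4/3)$, which gives the bound for $U_0$.

A point of $\OO$ within $L^2$ distance $\epsilon$ of $U$ differs from $\Phi^t$ by a tangent vector plus $O(4/3)$. Tangent vectors are $\sigma_3$-orthogonal to $\g_t\xi$, so the last claim follows from the size of $z$.
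\end{proof}

The next lemma is our substitute for dispersive estimates for $\HH^t$. Inverting a Birman--Schwinger operator as a convolution in time is an idea of \cite{Be}.

\begin{lemma}\label{lap}
Let the filter $\psi$ vanish near $\pm\Sigma\cup\{0,\pm\lambda\}$. Let $h\to0$ in $L^2$ as $t\to-\infty$, and set $g=(D-\HH^t)h$.
\begin{itemize}
\item[(1)] If $h=O_\X(\alpha)$ and $g=O_\Y(\beta)$ with $\alpha,\beta>0$, then $\psi(D)h=O_\X(\min(\beta,\alpha+1/4))$.
\item[(2)] If $h=O_\X(N)$, $g=z^N\sigma_3\g_tG_N+O_\Y(N+1/4)$ and $\psi(N\lambda)=1$, then
$\varpi\g_t^{-1}\psi(D)h=z^N\varpi\xi_N+O(N+1/4)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\tilde\psi$ vanishing near $\pm\omega$, with $\tilde\psi\psi=\psi$ and $1-\tilde\psi\in C_c^\infty$. Let $\mathcal K(t)$ be the kernel of $\tilde\psi(D)\G$. Up to errors that decrease rapidly as operators on $H^2$, it equals $-\im\tilde\psi(\A)e^{-\im t\A}$ for $t>0$ and $0$ for $t<0$. Since $\tilde\psi(\A)$ removes small wave numbers, nonstationary phase gives $c>0$ such that
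\begin{equation}\label{cone}
\|\varpi\mathcal K(t)\varpi(\cdot-y)\|_{H^2\to H^2}\lesssim_L\langle t\rangle^{-L}\qquad\text{for }|y|\le c|t|\text{ and all }L.
\end{equation}

Fix $t_0$. We may assume that $\epsilon(t_0)$ is small and that $\g_{t_0}$ is the identity. From $h=\G(\sigma_3V^th+g)$ we obtain
\begin{equation}\label{BS}
(1-\B(D))\tilde\psi(D)\varpi h=\varpi\tilde\psi(D)\G\big(\sigma_3(V^t-V)h+g\big).
\end{equation}
We estimate the right side for $|t-t_0|\le\epsilon(t_0)^{-1/300}$. The contribution of $g$ is controlled by \eqref{duh}. At the source time $s$, write $V^s-V=\int_{t_0}^s\dot V^{s'}ds'$. The integrand has order $2/3$ and is localized near $y(s')$. If $|t-s|\ge|t-t_0|$, then $|y(s')|\le c|t-s|$ and \eqref{cone} applies. The remaining $s$ fill an interval of length $2|t-t_0|$. Thus the right side is bounded in $H^2$ by $C\epsilon(t_0)^{\alpha'}\langle t-t_0\rangle^C$ for every $\alpha'<\min(\beta,\alpha+1/4)$.

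With $\tilde\B=\tilde\psi\B$ we have
\[
\psi(1-\B)^{-1}=\psi(1+\tilde\B+\tilde\B^2)+\psi\B^3(1-\B)^{-1}.
\]
The kernel of $\tilde\B(D)$ decreases rapidly by \eqref{cone}, and the last symbol is integrable together with all its derivatives. So $\psi(1-\B)^{-1}$ is the symbol of a convolution with finite moments. Applying it to \eqref{BS} bounds $\varpi\psi(D)h(t_0)$, and hence $V^t\psi(D)h$ in $\Y$. Now (1) follows from \eqref{duh} and
\[
\psi(D)h=\G\big(\sigma_3V^t\psi(D)h+\sigma_3[\psi(D),V^t]h+\psi(D)g\big).
\]

For (2), replace $z(s)^N\g_sG_N$ in \eqref{BS} by $z(t_0)^Ne^{-\im N\lambda(s-t_0)}G_N$. By Lemma \ref{low} the error has order $N+1/4$, with polynomial growth in $s-t_0$. It is localized along the path $y$, so it is estimated as above. The main term has frequency exactly $N\lambda$, and the resolvent identity turns it into $z(t_0)^N\varpi\xi_N$.
\end{proof}

\section{Proof of Proposition \ref{boot}}\label{pf}

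Let $\mu\le\infty$ be the largest number such that $\psi(D)U=O(\mu)$ for all periodic $\psi$ vanishing near $\lambda\Z$. Such a $\psi(D)$ is a filter times $\D^{600N}$, so $\mu\ge10N$ by \eqref{B3} and \eqref{ext}. Shrinking the support of $\chi$ changes $U_n$ by $O(\mu)$. Consequently, up to errors of order $\mu$, the maps $h\mapsto h_n$ act as disjoint projections on polynomials in $U$ and its delays, and indices add under multiplication.

For such $h$ and $g$ we define the following classes, where $|n|<N$:
\begin{align*}
h\in\Sc(\alpha)&:\quad h_n=O(\alpha+|n|),\quad h_{\ge N}=O_\X(\alpha+N),\quad h_{\ge N}=O(\alpha+1);\\
g\in\T(\alpha)&:\quad g_n=O_\Y(\alpha+|n|),\quad g_{\ge N}=O_\Y(\alpha+N).
\end{align*}
By \eqref{alg}, a product of three or more factors in $\Sc(\alpha_i)$ lies in $\T(\sum\alpha_i)$, provided $N+\sum\alpha_i\le\mu$.

\begin{lemma}\label{grade}
\begin{itemize}
\item[(1)] We have $U\in\Sc(0)$.
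\item[(2)] Suppose that $\mu=\infty$ and that the right side of \eqref{diff} is in $\T(\alpha)$, with $\alpha\ge0$. If $h=\D^kU$ satisfies $h_0=O(\alpha)$ and $h_{\pm1}=O(\alpha+1)$, then $h\in\Sc(\alpha)$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (1) set $h=U$ and $\alpha=0$. In both cases $h_{<2}\in\Sc(\alpha)$. Suppose that $h_{<n}\in\Sc(\alpha)$ for some $2\le n\le N$. The equation for $h$ then takes the form
\[
(D-\A-\sigma_3W)h_{\ge n}+(D-\A)h_{<n}\in\T(\alpha),\qquad W-V^t=O_\Y(1/4).
\]
Here $W=W^{(k)}$ in case (2), while in case (1) it is defined by $\N(U)=\N(U_{<n})+WU_{\ge n}$. If $h_{\ge n}=O_\X(\beta)$, filtering gives $(D-\HH^t)h_{\ge n}=O_\Y(\min(\alpha+n,\beta+1/4))$. Starting from $\beta=2/3$ and iterating Lemma \ref{lap}(1), we get $h_{\ge n}=O_\X(\alpha+n)$. Hence $(D-\A)h_{\ge n}=O_\Y(\alpha+n)$.

If $n<N$, then $e-\A$ is invertible for $e$ near $\pm n\lambda$. So $h_{\pm n}=O(\alpha+n)$ and the induction continues. If $n=N$, we conclude by \eqref{duh}.
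\end{proof}

The next lemma says that the positive modes are not excited.

\begin{lemma}\label{fast}
We have $\mu=\infty$.
\end{lemma}

\begin{proof}
Suppose $\mu<\infty$. Let $\psi$ be periodic and vanish near $\lambda\Z$, and set $h=\psi(D)U$. Let $\psi_1$ be periodic, equal to $1$ near $\operatorname{supp}\psi'$, and supported in a small neighborhood of that set. Let $\chi_0$ be real, even and periodic, equal to $1$ near $\lambda\Z$, and supported sufficiently close to $\lambda\Z$. Set $S=\chi_0(D)U$ and $W=\N'(S)$.

Since $\N$ is a polynomial, the frequencies of $\N(S)$ and $W$ are as close to $\lambda\Z$ as we wish. Also $\N(U)=\N(S)+W(U-S)+O_\Y(2\mu)$ and $\psi(D)F=O_\Y(\infty)$. Therefore
\begin{equation}\label{heq}
(D-\A-\sigma_3W)h=\sigma_3[\psi(D),W]\psi_1(D)U+O_\Y(2\mu).
\end{equation}

Call $\psi$ regular if it also vanishes near $\pm\Sigma$. Suppose that $\psi(D)U=O_\X(\beta)$ for all regular $\psi$. Since $W-V^t=O_\Y(1/4)$, equation \eqref{heq} and Lemma \ref{lap} improve $\beta$ to $\min(2\mu,\beta+1/4)$. By iteration and \eqref{duh}, for regular $\psi$ we get
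\begin{equation}\label{reg}
\psi(D)U=O_\X(2\mu),\qquad \psi(D)U=O(2\mu-N+1).
\end{equation}

By (H2) we can now take $\psi$ equal to $1$ near $\Sigma$ and to $0$ near $-\Sigma\cup\{0\}$. Then $\psi_1$ is regular, so the right side of \eqref{heq} is $O_\Y(2\mu)$. As $W$ is Hermitian, integration in time gives
\begin{equation}\label{charge}
\langle\sigma_3h,h\rangle=O(3\mu-2N+2)=O(2\mu+1).
\end{equation}
It remains to show that this indefinite form controls $h$.

By Lemma \ref{grade}(1) we can write $Wh=\sum_lW_lh+O_\Y(\mu+N)$. The sum is finite, $W_l=O_\Y(|l|)$ has frequencies near $l\lambda$, and $W_0-V^t=O_\Y(1/4)$. Take $E\in\lambda\Z$ with $E>\max\Sigma$. For $n\ge1$ let $h^{(n)}$ be the part of $h$ with frequencies outside $[-(n-1)\lambda,E+(n-1)\lambda]$. This cutoff is a filter on $h$, since $\psi$ vanishes near $\lambda\Z$. For $n\le0$ let $h^{(n)}=h$.

The cutoff commutes with $W_0$, and in $W_lh$ it sees only $W_lh^{(n-|l|)}$. For $n\ge1$ the frequencies of $h^{(n)}$ are allowed in Lemma \ref{lap}. Induction on $n$, with the iteration used in Lemma \ref{grade}, gives
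\[
h^{(n)}=O_\X(\mu+n),\qquad (D-\A)h^{(n)}=O_\Y(\mu+n)\qquad(1\le n\le N).
\]
Hence $h^{(N)}=O(\mu+1)$ by \eqref{duh}. The part of $h$ with frequencies in $[-(N-1)\lambda,0]$ is also $O(\mu+1)$, because $e-\A$ is invertible there.

Thus $h=\psi_+(D)h+O(\mu+1)$ for some $\psi_+\in C_c^\infty((0,\infty)\setminus\{\lambda\})$. By \eqref{freeze}, $h=\psi_+(\HH^t)h+O(\mu+1/4)$. For $v$ in the range of $\psi_+(\HH)$, hypothesis (H1) and the spectral theorem give
\[
\langle\sigma_3v,v\rangle=\langle H\HH^{-1}v,v\rangle\gtrsim\|v\|_{H^2}^2 .
\]
So \eqref{charge} yields $h=O(\mu+1/8)$. Applying $\mathcal C$ gives the same bound near $-\Sigma$. Together with \eqref{reg}, this contradicts the maximality of $\mu$.
\end{proof}

\begin{lemma}\label{slow}
For $k\ge1$ we have $\D^kU\in\Sc(\alpha_k)$, where $\alpha_k=(k+3)/24$.
\end{lemma}

\begin{proof}
Notice that $\D^kF\in\T((k+1)/4)$. Lemmas \ref{low} and \ref{grade}(2) give $\D U\in\Sc(1/4)$, which covers $k\le3$. Assume the claim up to $k+2$. Then the right sides of \eqref{diff} for the indices $k,\dots,k+3$ lie in $\T(\alpha_{k+3})$.

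Let $h=\D^kU$. We have $(D-\HH^t)h=O(\alpha_{k+3})$ and $(1-e^{2\pi\im\HH/\lambda})^2\chi(\HH)=0$. So \eqref{freeze} gives $\D^2h_0=O(\alpha_{k+3})$. Inserting this in the first harmonic of the equation for $\D^2h$, we find $(D-\HH^t)\D^2h_1=O(\alpha_{k+3}+1)$. Since $(1-e^{2\pi\im\HH/\lambda})\chi(\HH-\lambda)=0$, \eqref{freeze} now gives $\D^3h_{\pm1}=O(\alpha_{k+3}+1)$. Lemma \ref{grade}(2) proves the claim for $k+3$.
\end{proof}

We turn to the Fermi golden rule. By induction on $n\ge2$,
\begin{align*}
(D-\HH^t)U_n&=z^n\sigma_3\g_tG_n+O_\Y(n+1/4)&&(n\le N),\\
U_n&=z^n\g_t\xi_n+O(n+1/4)&&(n<N).
\end{align*}
The first line follows from $U\in\Sc(0)$ and the expansions of the lower harmonics. The second follows by applying \eqref{freeze} to $U_n-z^n\g_t\xi_n$, since $\chi(\HH-n\lambda)=0$. For $n=N$, Lemma \ref{lap}(2) gives the second line with the weight $\varpi\g_t^{-1}$.

Set $C(\sigma)=\sum_{|n|<N}e^{\im n\sigma}U_n$ and $C^\flat(\sigma)=\sum_{N\le|n|\le5N}e^{\im n\sigma}U_n$, and let $\oint$ denote the mean in $\sigma$. The terms of $\N(U)$ that are at least quadratic in $U_{\ge N}$ are $O(2N)$. So for $t\ge0$, equation \eqref{forced} gives
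\[
\dot I=-\sum_{|n|<N}n\Im\langle\N(U)_n,U_n\rangle
=-\Re\oint\langle\N(C)+\N'(C)C^\flat,\partial_\sigma C\rangle+O(2N+1).
\]
The first term under the integral is a derivative in $\sigma$. The second equals $\langle C^\flat,\partial_\sigma\N(C)\rangle$. The $n$th Fourier coefficient of $\N(C)$ is $O_\Y(|n|)$, and for $n=N$ it is $z^N\g_tG_N+O_\Y(N+1/4)$. We conclude that
\[
\dot I=-2N\Im\langle U_N,z^N\g_tG_N\rangle+O(2N+1/4)=2N\Gamma I^N+O(2N+1/4).
\]
For small $\epsilon_0$ this gives \eqref{B1} up to $t_*+1$. Since $U-U_0=O(1)$, Lemma \ref{low} gives \eqref{B2} and the lower bound on the distance. Lemma \ref{slow} gives \eqref{B3}. \qed

\section{Hypothesis (H1) for the cubic--quintic equation}\label{cq}

From now on $O$ has its usual meaning and $m$ is fixed. We argue along an arbitrary sequence of vortices with $\omega\to1$ and pass freely to subsequences, so all conclusions are uniform for $\omega$ near $1$. With $\rho=f^2$, the profile satisfies
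\begin{equation}\label{prof}
f''+f'/r=(m^2/r^2+\omega-4\rho+3\rho^2)f .
\end{equation}
Let $\rho_\omega=1+O(1-\omega)$ be the larger root of $\omega-4\rho+3\rho^2$. The maximum principle gives $\rho\le\rho_\omega$, so the derivatives of $f$ are bounded. The one-dimensional kink is $k(s)=(1+e^{2s})^{-1/2}$, and $\int k'^2=1/4$. The following picture was described formally in \cite{PW}.

\begin{lemma}\label{profile}
Let $R$ be the last radius where $\rho=1/2$. Then $(1-\omega)R\to1/2$. Along a subsequence, $f-f_*\to0$ uniformly on $[0,R/2]$, where $0<f_*<1$ solves \eqref{prof} with $\omega=1$ and $f_*(\infty)=1$. Also $f-k(\cdot-R)\to0$ uniformly on $[\sqrt R,\infty)$, and
\begin{align*}
&|\partial_r^l(f-\sqrt{\rho_\omega})|\lesssim_l\langle r\rangle^{-2-l}+e^{r-R}&&(r\le R),\\
&|\partial_r^lf|\lesssim_le^{-0.9(r-R)},\qquad f'/f\le-c&&(r\ge R).
\end{align*}
\end{lemma}

\begin{proof}
Set $G=\rho(\omega-2\rho+\rho^2)-f'^2$ and $E=-G-m^2\rho/r^2$. Then
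\begin{equation}\label{G}
G'=\frac{2f'^2}{r}-\frac{m^2\rho'}{r^2},\qquad
E(r)=\int_r^\infty\Big(\frac{2f'^2}{s}-\frac{2m^2\rho}{s^3}\Big)ds\ge-\frac{m^2\rho_\omega}{r^2}.
\end{equation}
Where $\rho\le1/8$ we have $(rf')'\ge rf/4$, so $\max\rho>1/8$.

We claim that the radii $r_1$ with $\rho(r_1)=1/8$ and $f'(r_1)\ge0$ are bounded. If $r_1$ is large, \eqref{G} gives $f'(r_1)\ge c$. Let $(r_0,r_1)$ be the largest subinterval of $(r_1/2,r_1)$ of this form on which $f'>0$. There $f\lesssim e^{-c(r_1-r)}$. So $E(r_0)$ is negative if $f'(r_0)=0$, and exponentially small if $r_0=r_1/2$. In both cases \eqref{G} gives $c/r_1\le C/r_1^2$, which proves the claim.

Hence $f$ converges locally to a positive solution $f_*\le1$ with $\omega=1$. For this solution
\begin{equation}\label{poh}
2\int_0^rs\rho(1-\rho)^2ds=r^2G+m^2\rho=-r^2E\le m^2 .
\end{equation}
So $f_*$ tends to $0$ or to $1$. In the first case it would decay exponentially, which contradicts \eqref{poh}. The strong maximum principle gives $f_*<1$.

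Since $E(r)\le E(r_0)+Cr_0^{-2}$ for $r\ge r_0$, it follows that $E\to0$ as $r\to\infty$ and $\omega\to1$. Thus every local limit of $f$ at diverging radii is $0$, $1$ or a kink, and the claim excludes increasing kinks. This gives the stated convergence. The pointwise bounds follow from the comparison principle, applied to \eqref{prof} and its derivatives near the nondegenerate equilibria $\sqrt{\rho_\omega}$ and $0$. Finally $G(R/2)=-(1-\omega)(1+o(1))+O(R^{-4})$, while \eqref{G} gives $G(R/2)=-(1+o(1))/(2R)$.
\end{proof}

The \emph{sector} $j$ consists of the vectors
\[
\eta=\big((p-q)e^{\im(j+m)\theta},\,(p+q)e^{\im(j-m)\theta}\big)
\]
with $p,q$ radial. We write $\eta=(p,q)$. By symmetry it suffices to treat $j\ge0$ and real $p,q$. Then $\langle H\eta,\eta\rangle=4\pi Q_j(\eta)$ and $\langle\sigma_3\eta,\eta\rangle=4\pi K(\eta)$, where
\begin{gather*}
Q_j=\int\Big(pL_+p+qL_-q+\frac{j^2(p^2+q^2)-4mjpq}{r^2}\Big)r\,dr,\qquad K=-2\int pq\,r\,dr,\\
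L_-=-\partial_r^2-r^{-1}\partial_r+m^2r^{-2}+\omega-4\rho+3\rho^2,\qquad L_+=L_--8\rho+12\rho^2 .
\end{gather*}
We use the same letters for the bilinear forms, and $\|\cdot\|$ for $L^2$ norms. We have
\begin{equation}\label{ids}
L_-f=0,\qquad (L_++r^{-2})f'=2m^2f/r^3,\qquad Q_{j+1}\ge Q_j\ \text{ for }j\ge m .
\end{equation}
The next lemma is proved in Appendix \ref{app}. It contrasts with the Ginzburg--Landau equation, whose multiple vortices have negative directions, see \cite{DLMWY}.

\begin{lemma}\label{core}
For $f=f_*$ and $\omega=1$ we have $Q_j(\eta)\gtrsim\|\nabla\eta\|^2+\|p\|^2+\|q/\langle r\rangle\|^2$ in each of the following cases: $j\ge2$; $j=1$ and $p(1)=0$; $j=0$ and $q=0$.
\end{lemma}

Let $\gamma$ be a fixed smooth function of $r/R$, equal to $0$ for $r\le R/4$ and to $1$ for $r\ge R/2$. The vectors $Z_1=(\gamma f',0)$ and $Z_2=(0,\gamma f)$ change the position and the phase of the boundary. Decompose
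\[
\eta=dZ_1+bZ_2+\eta^\circ,\qquad \eta^\circ(R)=0,
\]
and set
\[
|\eta|_*^2=b^2+\|\nabla\eta^\circ\|^2+\|p^\circ\|^2+\|q^\circ/\langle r\rangle\|^2+\|q^\circ\|^2_{L^2(r>R)} .
\]
When $d=0$, the Gagliardo--Nirenberg and Poincar\'e inequalities give
\begin{equation}\label{GN}
\|\eta\|_{L^a}\lesssim R^{2/a}|\eta|_*\quad(2\le a<\infty),\qquad
\int e^{-|r-R|/2}|\eta^\circ|^2r\,dr\lesssim|\eta|_*^2 .
\end{equation}

\begin{lemma}\label{forms}
Fix $j$, and let $\eta,\eta'$ have $d=0$. Then
\begin{gather*}
Q_j(Z_1)=\frac{j^2-1+o(1)}{4R},\qquad |Q_j(Z_1,\eta)|\lesssim R^{-1}|\eta|_*,\\
K(Z_1)=0,\qquad |K(Z_1,\eta)|\lesssim R|\eta|_*,\qquad |K(\eta,\eta')|\lesssim R|\eta|_*|\eta'|_* .
\end{gather*}
In the three cases of Lemma \ref{core} we have $Q_j(\eta)\sim|\eta|_*^2$.
\end{lemma}

\begin{proof}
By \eqref{ids}, for every $\eta$,
\begin{equation}\label{QZ}
Q_j(Z_1,\eta)=\int\Big[\Big(\frac{j^2-1}{r^2}\gamma f'+\frac{2m^2}{r^3}\gamma f-2\gamma'f''-f'\Delta\gamma\Big)p-\frac{2mj}{r^2}\gamma f'q\Big]r\,dr .
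\end{equation}
With Lemma \ref{profile} and \eqref{GN}, this gives the displayed bounds.

For the last claim take $\gamma_1^2+\gamma_2^2=1$, with transition in $[\sqrt R,R/4]$ and $|\gamma_i'|\lesssim1/(r\log R)$. The localization error is $o(1)|\eta|_*^2$. On the inner piece, the potentials of $L_+$ and $L_-$ differ from those for $f_*$ by $o(1)$ and $o(\langle r\rangle^{-2})$ respectively, the latter because it equals $\Delta f/f$. So Lemma \ref{core} applies there.

On the outer piece, the form of $L_+$ is comparable to $\|p\|_{H^1}^2$. Indeed $p(R)=0$, and the limiting operator on the line is nonnegative, with kernel spanned by $k'$ and a spectral gap. For $q=f\varphi$, the form of $L_-+j^2/r^2$ is $\int\rho(\varphi'^2+j^2\varphi^2/r^2)r\,dr$. It controls $b^2=\varphi(R)^2$. It controls the remaining terms of $|(0,q)|_*^2$ by Hardy's inequality with exponential weights, applied to $\varphi-b\gamma$. Finally, the coupling term is $O(R^{-1/2})\|p\|\,\|q/r\|$.
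\end{proof}

In sector $1$, translations and Galilean boosts give $T=(f',mf/r)$ and $B=(0,rf)$. They satisfy
\begin{equation}\label{TB}
Q_1(T,\cdot)=0,\qquad Q_1(B,\cdot)=2K(T,\cdot),\qquad K(T)=K(B)=0,
\end{equation}
and $K(T,B)=\int\rho r\,dr=R^2/2+O(R)$. Our approximation to the precession mode is
\[
\xi^0=R(T-Z_1)+\frac mRB=\Big(R(1-\gamma)f',\ mf\Big(\frac Rr+\frac rR\Big)\Big).
\]

\begin{lemma}\label{spec}
The vortices with $\omega$ near $1$ form finitely many analytic branches over an interval $(\omega_m,1)$. They satisfy (H1), with $\lambda=2mR^{-2}+O(R^{-3})$ and $\min\Sigma/\lambda\to\infty$. The vector $\xi$ is a multiple of $\xi^0+\eta$, where $\eta$ is in sector $1$, $|\eta|_*=O(1/R)$ and $d=o(1)$.
\end{lemma}

\begin{proof}
\emph{Sectors $j\ge2$.} By Lemma \ref{forms}, $Q_j-eK\gtrsim d^2/R+|\eta|_*^2$ for $|e|\le cR^{-3/2}$. By \eqref{ids}, positivity holds for all $j\ge2$ with the same $c$.

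\emph{Sector $0$.} By Lemma \ref{forms}, $L_+$ is invertible. So each vortex lies on a local analytic branch. Positivity persists along it, because $f$ is the ground state of $L_-$. By Lemma \ref{profile}, the vortices with $\omega$ in a compact subinterval form a compact set. This proves the first assertion.

Write $\partial_\omega f=d\gamma f'+p^\circ$, and test $L_+\partial_\omega f=-f$ with $\gamma f'$ and $p^\circ$. With elliptic regularity we get
\begin{equation}\label{domega}
d=-2R^2(1+o(1)),\qquad \|e^{\im m\theta}p^\circ\|_{H^2}\lesssim R .
\end{equation}
In particular $\int f\partial_\omega f\,r\,dr\sim R^3$.

On $\mathcal Y$ we have $\int pfr\,dr=0$. So $|d|\lesssim\|p^\circ\|$, and the form of $L_+$ controls $d^2+\|p^\circ\|^2$. Thus $Q_0>0$ on $\mathcal Y$. Subtracting a multiple of $f$ from $q$ changes neither $Q_0$ nor $K$. If we arrange $q(R)=0$, Poincar\'e's inequality gives $|K|\lesssim RQ_0$. So nonzero eigenvalues satisfy $|e|\gtrsim1/R$.

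\emph{Sector $1$.} Let $\mathcal Y_1$ be the $K$-orthogonal complement of $T$ and $B$, and let $\mathcal Z=\{\eta\in\mathcal Y_1:p(1)=0\}$. The condition $K(\eta,B)=0$ gives $|d|\lesssim|\eta|_*$. Let $Q^e=Q_1-eK$, where $e=(2m+\nu)/R^2$ and $\nu$ ranges over a bounded set. By Lemma \ref{forms}, $Q^e\sim|\cdot|_*^2$ on $\mathcal Z$.

For $\nu=0$, formulas \eqref{QZ} and \eqref{TB} give
\[
Q^e(\xi^0,\eta)=\int\Big[2m^2f\Big(\frac r{R^3}-\frac{\gamma R}{r^3}\Big)p+R(2\gamma'f''+f'\Delta\gamma)p+2m\gamma f'\Big(\frac R{r^2}-\frac1R\Big)q\Big]r\,dr .
\]
Also $K(\xi^0)=-mR^2+O(R)$ and $|K(\xi^0,\eta)|\lesssim R\sqrt{\log R}\,(|d|+|\eta|_*)$. Hence
\[
Q^e(\xi^0)=m\nu+O(1/R),\qquad |Q^e(\xi^0,\eta)|\lesssim\frac{1+|\nu|\sqrt{\log R}}{R}(|d|+|\eta|_*).
\]
Direct integration gives $K(\xi^0,B)=O(R\log R)$ and $K(\xi^0,T)=O(1)$. So adding $O(R^{-1}\log R)Z_1+O(R^{-2})B$ to $\xi^0$ yields a vector $\xi^1\in\mathcal Y_1$ that satisfies the same estimates, and $\mathcal Y_1=\R\xi^1\oplus\mathcal Z$.

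The minimum of $Q^e$ on $\xi^1+\mathcal Z$ is therefore $m\nu+O(1/R)$. It vanishes for some $\nu=O(1/R)$. By \eqref{TB} the minimizer is then an eigenvector. It has the stated form, and $K<0$ on it. Taking $e=0$, we see that $Q_1$ is nondegenerate on $\mathcal Y_1$ with exactly one negative direction. Since $Q_1(\xi)=\lambda K(\xi)<0$, it is positive on the $K$-orthogonal complement of $\xi$. Any other eigenvalue with bounded $\nu$ would have $\nu=O(1/R)$ and would give a second negative direction, which is impossible.

Thus $H>0$ on $\mathcal Y$. Coercivity follows because the essential spectrum of $H$ is $[\omega,\infty)$.
\end{proof}

\begin{lemma}\label{mono}
For $\omega$ near $1$ we have $\partial_\omega\lambda<0$.
\end{lemma}

\begin{proof}
Let a dot denote $|d|^{-1}\partial_\omega$, with $d$ as in \eqref{domega}. Then $\dot f=-\gamma f'+O_{H^2}(1/R)$, and by its equation $\dot f$ decays like $e^{-(r-R)/2}$ for $r\ge R$. Write the eigenvector as $\xi^2+\eta^\circ$, where
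\[
\xi^2=RT-R'Z_1+m'B/R,\qquad R'=R+o(1),\qquad m'=m+O(1/R),
\]
with $\eta^\circ(R)=0$ and $|\eta^\circ|_*=O(1/R)$. We let $f$ vary in $T,Z_1,B$, and freeze $R,R',m',\gamma,\eta^\circ$ and $e=\lambda$. Since the eigenvector is a null vector of $Q^e$, the derivative of $Q^e(\xi^2+\eta^\circ)$ equals $\dot\lambda K(\xi^2+\eta^\circ)$.

The derivative of $Q^e(\eta^\circ)$ is bounded by $C\int(|\dot f|+R^{-2})|\eta^\circ|^2r\,dr$, which is $O(R^{-2})$ by \eqref{GN}. Next,
\[
Q^e(\xi^2,\eta^\circ)=-R'Q_1(Z_1,\eta^\circ)+K\big((2m'/R-eR)T+eR'Z_1-em'B/R,\ \eta^\circ\big).
\]
By \eqref{QZ} this expression is linear in $f$. Replacing $f$ by $\dot f$ gives $O(R^{-1/2})|\eta^\circ|_*=O(R^{-3/2})$. Finally,
\begin{multline*}
Q^e(\xi^2)=R'^2\int\Big(r\gamma'^2f'^2+\frac{m^2\gamma^2\rho'}{r^2}\Big)dr+\frac{2m'^2}{R^2}\int\rho r\,dr\\
+mR'\Big(eR-\frac{2m'}R\Big)\int\gamma'\rho\,dr+em'\int\Big(1-\frac{R'}R\gamma\Big)r^2\rho'\,dr .
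\end{multline*}
Each of the first two terms has derivative $(2m^2+o(1))/R$. The last two have derivative $O(R^{-2})$. As $K(\xi^2+\eta^\circ)<0$, we get $\dot\lambda<0$.
\end{proof}

\section{Nonresonance and the Fermi golden rule}\label{fgr}

Fix a branch over $(\omega_m,1)$, with $\omega_m$ so close to $1$ that $\lambda$ decreases and $\min\Sigma>2\lambda$. We call a function \emph{fast} if it belongs to $e^{-\kappa\langle r\rangle}L^2$. In a fixed sector, $e-\HH$ is an ordinary differential operator whose exponents at infinity are $\pm\sqrt{\omega-e}$ and $\pm\sqrt{\omega+e}$. For $e>0$ none of them has real part $-\kappa$. Hence, after conjugation by the weight, $e-\HH$ is a Fredholm operator on fast functions. It depends analytically on $(\omega,e)$, \emph{also across $e=\omega$}. Eigenfunctions with $e>\omega$ are fast.

\begin{lemma}\label{nonres}
The set $\mathcal R$ of the $\omega\in(\omega_m,1)$ where (H2) fails is relatively closed and countable.
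\end{lemma}

\begin{proof}
By its description in terms of $1-\B(e)$, the set $\Sigma(\omega)$ is locally bounded and has closed graph. So $\mathcal R$ is closed.

Each point $(\omega,e)$ of this graph is of one of three types: $e=\omega$; $e<\omega$ is an eigenvalue in some sector; $e$ has a fast eigenfunction in some sector. In a given sector, each of the last two conditions defines locally a complex analytic set, on which $e$ is real whenever $\omega$ is real. A Puiseux series with this property has only integer powers, as in Rellich's theorem. So these sets are locally finite unions of points and analytic graphs $e=e(\omega)$.

Suppose that $\mathcal R$ is uncountable. Then on some interval there are analytic functions $e_1,e_2$, each of a fixed type, with $e_1+e_2=n\lambda$. Continue them to the right as far as possible, allowing a change of type, and let $\omega_0$ be the endpoint. Since $\min\Sigma/\lambda\to\infty$, we have $\omega_0<1$. Each $e_i$ has a limit at $\omega_0$, because its cluster set is an interval contained in the countable set $\Sigma(\omega_0)$. By the previous paragraph, $e_i$ continues past $\omega_0$ unless it is of the second type and tends to the threshold. This cannot happen to both functions: we would have $n\lambda<2\omega$ for $\omega<\omega_0$ with equality at $\omega_0$, against Lemma \ref{mono}.

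Suppose it happens to $e_1$, in sector $j$. Then $e_1=n\lambda-e_2$ is analytic at $\omega_0$. Let $\varkappa=\sqrt{\omega-e_1}$ and $l=|j+m|$. The free Green function of the first component is $I_l(\varkappa r_<)K_l(\varkappa r_>)$. It is the sum of a kernel entire in $\varkappa^2$ and of the rank one kernel $\pm\log\varkappa\,I_l(\varkappa r)I_l(\varkappa r')$. So along $e_1$ the Fredholm determinant of the eigenvalue problem is $A_1(\omega)+A_2(\omega)\log\varkappa$, with $A_1,A_2$ analytic at $\omega_0$. It vanishes for $\omega<\omega_0$, hence $A_1=A_2=0$.

The determinant therefore still vanishes if $K_l$ is replaced by $K_l+cI_l$. So for each $c$ there is a nonzero solution, regular at $0$, which equals $(\beta_c(K_l+cI_l)(\varkappa r),0)$ at infinity up to a fast function. The Wronskian of two regular solutions is zero, which gives $\beta_0\beta_1=0$. Thus $e_1$ is of the third type, and it continues past $\omega_0$. This contradicts the choice of $\omega_0$.
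\end{proof}

Now fix an order $n_0$ and let $\omega\to1$. By Lemma \ref{spec}, the numbers $n\lambda$ with $2\le n\le n_0$ belong to the resolvent set. So \eqref{rec} defines exponentially decaying vectors $\xi_n$, and $\xi_n$ lies in sector $n$. Multiplying $\xi_1$ by $c$ multiplies $\xi_n$ by $c^n$, so we may normalize $\xi_1=-\frac12(\xi^0+\eta)$. Write $\xi_n=(a_n^+e^{\im(n+m)\theta},a_n^-e^{\im(n-m)\theta})$.

\begin{lemma}\label{shape}
For $n\le n_0$, locally uniformly in $s$,
\[
a_n^\pm(R+s)\to[w^n]\,(1-w)^{\mp m}k(s-d^0(w)),\qquad d^0(w)=-2m^2\sum_{l\ge2}\frac{w^l}{l+1}.
\]
\end{lemma}

\begin{proof}
We work with power series in $z$ modulo $z^{n_0+1}$. Compositions are defined by Taylor's formula, so complex displacements make sense and the chain rule holds. The series $U=\sum z^n\xi_n$ satisfies
\[
(-\Delta+\omega-\lambda\sigma_3z\partial_z)U+\N(U)=0 .
\]

\emph{Step 1: change of variables.} Set $w=ze^{\im\theta}$, $\zeta=x_1+\im x_2$ and
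\[
\Theta^0=\im m\theta-\frac m2\big[\log(1-Rw/r)+\log(1-rw/R)\big].
\]
This is the phase of the displaced vortex and of its image. It is harmonic, and $\partial_r\Theta^0=0$ at $r=R$. We cut the bracket off smoothly between $2R$ and $3R$, which causes exponentially small errors. For series $d(w)=\sum_{n\ge1}d_nw^n$ and $b(w)=\sum_{n\ge1}b_nw^n$, define
\begin{gather*}
X^0=x+\tfrac12(1-\gamma)Rz\,(1,\im),\qquad X=X^0+\gamma\,d(w)\,x/r,\\
\Theta=\Theta^0\circ X^0+\gamma b(w),\qquad \Psi=\Theta-\im m\theta,\\
\tilde U=e^{-\Psi\sigma_3}\,U\circ X=\Phi+\sum_{n\ge1}z^n\tilde\xi_n .
\end{gather*}
For $r\le R/4$ the map $X$ is the translation $(\zeta,\bar\zeta)\mapsto(\zeta,\bar\zeta+Rz)$, and $\Psi=-\frac m2\log(1-z\zeta/R)$. So $\tilde\xi_n$ is smooth, and it lies in sector $n$.

We have $\tilde\xi_n=\eta_n+d_nZ_1+b_nZ_2$, where $\eta_n$ is its value for $d_n=b_n=0$. We choose $d_n,b_n$ successively so that $\tilde\xi_n(R)=0$, and we claim that
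\begin{equation}\label{claim}
|\tilde\xi_n|_*+|b_n|=O(1/R),\qquad d_n\to[w^n]d^0 .
\end{equation}
For $n=1$ the transformation cancels $-\frac12\xi^0$, so \eqref{claim} follows from Lemma \ref{spec}. Let $n\ge2$, assume \eqref{claim} for smaller indices, and set $d_n=b_n=0$ in $X$ and $\Psi$.

Let $\nabla_X$ and $\Delta_X$ be the pullbacks of $\nabla$ and $\Delta$, and let $\partial_X=z\partial_z-(z\partial_zX)\cdot\nabla_X$. Then
\begin{gather*}
(-\Delta+\omega-\lambda\sigma_3z\partial_z)\tilde U+\N(\tilde U)=\mathcal P\tilde U,\\
\mathcal P=e^{-\Psi\sigma_3}(\Delta_X+\lambda\sigma_3\partial_X)e^{\Psi\sigma_3}-\Delta-\lambda\sigma_3z\partial_z=\sum_{l\ge1}z^l\mathcal P_l .
\end{gather*}
The coefficient of $z^n$ gives
\begin{equation}\label{order}
(H-n\lambda\sigma_3)\eta_n=\mathcal P_n\Phi+\sum_{0<l<n}\mathcal P_{n-l}\tilde\xi_l-\tilde G_n,
\end{equation}
where $\tilde G_n$ is at least quadratic in the $\tilde\xi_l$ with $l<n$. We pair the right side with $Z_1$, and with vectors $\eta$ having $d=0$, using the product $\int(pp'+qq')r\,dr$.

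\emph{Step 2: the error terms.} Between fixed sectors, $\mathcal P_l$ has the form
\begin{align*}
&O(R^{-1})\nabla+O(R^{-2})&&(r\le R/4),\\
&O(1)\nabla^2+O(R^{-1})\nabla+O(R^{-2})&&(R/4\le r\le R/2),\\
&O(R^{-2})\partial_r^2+O\big(R^{-2}\min(\langle r-R\rangle,R)\big)\partial_r+O(R^{-2})&&(r\ge R/2).
\end{align*}
The last line uses $\partial_r\Psi=0$ at $r=R$. A derivative of a second order coefficient gains a factor $R^{-1}$. Integrating by parts once and using \eqref{GN}, we see that $\mathcal P_{n-l}\tilde\xi_l$ contributes $O(1/R)|\eta|_*$ against $\eta$, and $O(R^{-5/2})$ against $Z_1$.

The potential energy is a function of $(f+p)^2-q^2$. So every trilinear term in the pairing of $\tilde G_n$ with $\eta$ contains a factor $p$. By \eqref{GN} it is bounded by $CR$ times the product of the three norms $|\cdot|_*$. Terms of higher degree are bounded by $CR^2$ times the product of the norms. Thus $\tilde G_n$ contributes $O(1/R)|\eta|_*$ against $\eta$. Against $Z_1$ it contributes $O(R^{-2})$, by the second inequality in \eqref{GN}.

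\emph{Step 3: the main term.} The components of $\mathcal P\Phi$ are
\begin{align*}
p&=(\Delta_X-\Delta)f+\big(\nabla_X\Theta\cdot\nabla_X\Theta+m^2/r^2+\lambda\partial_X\Theta\big)f,\\
-q&=f\Delta_X\Theta+2\nabla_X\Theta\cdot\nabla_Xf+\lambda\partial_Xf .
\end{align*}
For $r\le R/4$ we have $\Delta_X\Theta=0$ and $[z^n]\Psi=\frac{m}{2n}(\zeta/R)^n$. For $R/4\le r\le2R$ we have $\Delta_X\Theta=O(R^{-3})$. Indeed $\Theta^0$ is harmonic, $b=O(1/R)$, and $X-X^0$ has size $O(1)$ and varies on the scale $R$. Since $n\ge2$, the coefficients of $z^n$ therefore satisfy
\[
|p|\lesssim R^{-2}\big(1_{r\le R}+e^{-|r-R|/2}\big),\qquad
|q|\lesssim R^{-2}\big(\langle r\rangle^{-1}1_{r\le R}+e^{-|r-R|/2}\big).
\]
So $\mathcal P_n\Phi$ contributes $O(1/R)|\eta|_*$ against $\eta$.

Near $r=R$ we have
\[
\Delta_X=\partial_r^2+(r+d)^{-1}\partial_r+(r+d)^{-2}(\partial_\theta-d_\theta\partial_r)^2 .
\]
At $r=R$, up to $O(1/R)$, we have $\Theta_\theta=\im m/(1-w)$ and $z\partial_z\Theta=mw/(1-w)$. Using $\lambda R^2\to2m$, we obtain
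\[
R^2p(R+s)=-(d+d_{\theta\theta})k'(s)+d_\theta^2k''(s)-\frac{m^2w^2}{(1-w)^2}k(s)+o(1).
\]
Recall that $d_n=0$ here, that $\int k'k''=0$ and that $\int kk'=-1/2$. So $\mathcal P_n\Phi$ contributes $(m^2(n-1)+o(1))/(2R)$ against $Z_1$.

\emph{Step 4: conclusion.} Insert $\eta_n=\tilde\xi_n-d_nZ_1-b_nZ_2$ in \eqref{order} and use Lemma \ref{forms}. Testing with $\tilde\xi_n-b_nZ_2$ gives $|\eta_n|_*\lesssim(1+|d_n|)/R$. Testing with $Z_1$ then gives
\[
-\frac{n^2-1+o(1)}4\,d_n=\frac{m^2(n-1)}2+o(1).
\]
This proves \eqref{claim}. Undoing the change of variables gives the lemma in the sense of distributions in $s$. By induction, the $a_n^\pm(R+\cdot)$ solve linear ODEs whose coefficients and sources converge smoothly. So the convergence is locally uniform, with all derivatives.
\end{proof}

\begin{lemma}\label{tail}
There is $N_0=N_0(m)$ such that, for each fixed $n\ge N_0$, the vector $\xi_n$ is not fast when $\omega$ is sufficiently close to $1$.
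\end{lemma}

\begin{proof}
Let $s=r-R$. For $s\ge s_0$ the potential $V$ is small, and $\omega\pm l\lambda\to1$ for $l\le n$. By Lemma \ref{shape}, the comparison principle and induction, $|a_l^\pm|\lesssim e^{-0.9s}$ there, uniformly in $\omega$. Hence
\[
\big(-\partial_r^2-r^{-1}\partial_r+(n+m)^2r^{-2}+\omega-n\lambda\big)a_n^+=O(e^{-2.7s}).
\]
Integrating from infinity, $a_n^+=cK_{n+m}(\sqrt{\omega-n\lambda}\,r)+O(e^{-2.7s})$, with a uniform remainder. If $\xi_n$ is fast, then $c=0$.

On the other hand $k(s)=e^{-s}+O(e^{-3s})$. So the limit of $a_n^+$ in Lemma \ref{shape} is $\mathsf T_ne^{-s}+O(e^{-3s})$, where $\mathsf T_n=[w^n](1-w)^{-m}e^{d^0(w)}$. It suffices to prove that $\mathsf T_n\ne0$ for large $n$.

We have $d^0=2m^2(w^{-1}\log(1-w)+1+w/2)$, so the generating function of the $\mathsf T_n$ is \eqref{gen}. With $L=2m^2-m$, near $w=1$,
\[
\mathsf T(w)=\text{polynomial}+2m^2e^{3m^2}(1-w)^{L+1}\log(1-w)+O(|1-w|^{L+3/2}).
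\]
If a function is holomorphic in $\C\setminus[1,\infty)$ and is $O(|1-w|^a)$ at $1$, then its Taylor coefficients are $O(n^{-a-1})$, see \cite[Theorem VI.3]{FS}. Hence
\[
\mathsf T_n=(-1)^L\,2m^2e^{3m^2}(L+1)!\;n^{-L-2}(1+o(1)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ver}]
Lemmas \ref{profile}, \ref{spec} and \ref{nonres} give everything except (H3). There are finitely many branches, so it is enough to treat one. Increase $\omega_m$ so that $\omega/\lambda>N_0$ on $(\omega_m,1)$.

Fix $N\ge N_0$. By Lemma \ref{mono}, the set $J=\{\omega:(N-1)\lambda<\omega\}$ is an interval with right endpoint $1$. For $2\le n<N$, the resolvent at $n\lambda$ exists when $\omega$ is near $1$. By the analytic Fredholm theorem it is meromorphic on $J$. The decay estimates following \eqref{rec} are locally uniform, so $e^{\kappa\langle r\rangle}G_N$ is meromorphic on $J$ with values in $L^2$.

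Consider the set of $\omega\in J$ for which
\begin{equation}\label{over}
(N\lambda-\HH)\eta=\sigma_3G_N
\end{equation}
has a fast solution in sector $N$. Locally, the Fredholm property reduces \eqref{over} to a finite linear system with meromorphic coefficients. The ranks of its matrix and of its augmented matrix are constant outside a discrete set. As $J$ is connected, either our set or its complement is discrete in $J$. For $\omega$ near $1$, the only $L^2$ solution of \eqref{over} is $\xi_N$, which is not fast by Lemma \ref{tail}. So our set is discrete in $J$.

Now let $(N-1)\lambda<\omega<N\lambda$ and $\omega\notin\mathcal R$. If $\Gamma=0$, then $\xi_N$ has no outgoing wave, and so it is a fast solution of \eqref{over}. Thus the zeros of $\Gamma$ are discrete in each such interval. The points that separate these intervals belong to $\mathcal R$. Hence the union of $\mathcal R$ with the zeros of $\Gamma$ is countable and relatively closed.
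\end{proof}

\appendix
\section{Appendix: proof of Lemma \ref{core}}\label{app}

Here $f=f_*$ and $\omega=1$. Set $a=1-\rho$ and $y=rf'/f$. At the origin $y\to m$. At infinity $a=m^2/(2r^2)+O(r^{-4})$ and $f'=O(r^{-3})$.

\emph{The profile.} By \eqref{prof}, the function $v=ra-y$ satisfies
\[
v'=a(1-4v)+2v+(v^2-m^2)/r,\qquad v(0)=-m,\qquad v(\infty)=0 .
\]
Where $v=1/4$ we have $v'=1/2-(m^2-1/16)/r$, which is strictly increasing in $r$. So $\{v>1/4\}$ has no bounded component, and therefore
\begin{equation}\label{key}
ra\le y+1/4 .
\end{equation}

We claim that $f'>0$. Otherwise let $r_1$ be its first zero. Then $f''(r_1)<0$, because $f'=f''=0$ would force $f'''<0$. Hence $m^2/r_1^2<a(3\rho-1)\le1/3$ at $r_1$. By \eqref{key}, $\rho>2/3$ at every zero of $f'$. At the next zero $r_2$ we have $\rho(r_2)<\rho(r_1)$ and $m^2/r_2^2\ge a(3\rho-1)$. This is impossible, since $(1-\rho)(3\rho-1)$ decreases on $[2/3,1]$.

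The function $G=\rho a^2-f'^2$ has the sign of $ra-y$. It is negative near $0$ and positive near infinity, so it has finitely many zeros. Let $(r_-,r_+)$ be a component of $\{G>0\}$, and set $x=a/a(r_-)$. On this component
\begin{equation}\label{two}
\frac{2m^2x}{1+x}\le ra<2m^2 .
\end{equation}
For the upper bound, notice that $\rho'\le2\rho a$ and that $r^2G$ vanishes at $r_+$. So \eqref{poh} gives
\[
0<r^2G\le\int_r^{r_+}(m^2-ra(s))\rho'(s)\,ds=(a-a(r_+))\Big(m^2-r\,\frac{a+a(r_+)}2\Big).
\]
For the lower bound we may assume $ra(r_-)\le2m^2$. Then, for $0\le\beta\le a(r_-)$, the function $\beta/s-m^2/s^2$ increases on $s\le r$. So \eqref{G} gives
\[
0<G\le\int_{r_-}^r\Big(\frac{a(s)}r-\frac{m^2}{r^2}\Big)\rho'(s)\,ds
=(a(r_-)-a)\Big(\frac{a(r_-)+a}{2r}-\frac{m^2}{r^2}\Big),
\]
which proves \eqref{two}.

\emph{Reduction to positivity.} At infinity $L_+=-\Delta+4+O(r^{-2})$ and $L_-=-\Delta+O(r^{-4})$. So, for the norm in Lemma \ref{core}, $Q_j$ is a compact perturbation of a coercive form. It suffices to prove that $Q_j$ is nonnegative and has no admissible null vector. By density we may compute with functions in $C_c^\infty(0,\infty)$.

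As in the Ginzburg--Landau theory \cite{Mi,DFK}, we factor out the symmetries by setting $p=f'\alpha$ and $q=f\varphi$. With $P=m\alpha/r$, the identities \eqref{ids} give
\[
Q_j=\int\Big[rf'^2\alpha'^2+\frac{j^2-1}rf'^2\alpha^2+\rho'(P^2-2jP\varphi)+\rho\Big(r\varphi'^2+\frac{j^2\varphi^2}r\Big)\Big]dr .
\]
In particular
\[
Q_1=\int\big[rf'^2\alpha'^2+\rho'(P-\varphi)^2+r\rho(\varphi'+\varphi/r)^2\big]dr .
\]
Its null vectors are the multiples of $T$, which settles $j=1$. If $j\ge\max(2,2m-1)$, then $Q_j-Q_1\ge2m(j-1)\int(p-q)^2dr/r$, and this is positive on $T$. There remain $j=0$ and $2\le j\le2m-2$.

Let $t(r)$ be piecewise constant, such that $tG$ has only downward jumps. Use the inequality
\[
rf'^2\alpha'^2\ge2tG\alpha\alpha'-\frac{t^2G^2\alpha^2}{rf'^2},
\]
integrate by parts, and apply \eqref{G}. With $g=G/f'^2=(ra/y)^2-1$, we obtain
\begin{gather}
Q_j\ge\int\Big[\rho'(\Lambda P^2-2jP\varphi)+\rho\Big(r\varphi'^2+\frac{j^2\varphi^2}r\Big)\Big]dr,\label{Lam}\\
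\Lambda=1+t+(j^2-1-2t-t^2g^2)\frac y{2m^2}.\nonumber
\end{gather}
Where $G\le0$ we take $t=j-1$. There $|g|<1$, so $\Lambda>j$.

\emph{The case $j=0$.} Take $t=0$ where $G>0$. There $\Lambda=1-y/(2m^2)>0$ by \eqref{two}. So $\Lambda>0$ everywhere, which settles this case.

\emph{The case $2\le j\le2m-2$.} Let $x_0=3/(8m^2-3)$. On each component of $\{G>0\}$, take $t=\frac32(j-1)$ while $x>x_0$, and $t=0$ afterwards. Where $t=0$ we have $\Lambda\ge1$. Where $x>x_0$, inequalities \eqref{key} and \eqref{two} give $y\ge1/2$, and then
\[
yg^2\le\frac1{4y}\Big(1+\frac1{8y}\Big)^2\le\frac{25}{32},\qquad
\Lambda\ge\Lambda_0:=j+(j-1)\Big(\frac12-\frac{161j-97}{256m^2}\Big).
\]
We claim that $\Lambda_0>j$ and $(1-x_0)/\Lambda_0+x_0\le1/j$. Both follow from
\[
\frac{161j-97}{256m^2}+\frac{3j}{8m^2-3-3j}\le\frac12 .
\]
The left side increases with $j$, so we may take $j=2m-2$. For $m=2$ it equals $\frac{225}{1024}+\frac6{23}<\frac12$. For $m\ge3$ each summand is less than $\frac14$, because $64m^2-322m+419>0$ and $(2m-3)(4m-9)>0$. This proves the claim.

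It follows that $\int_{r_-}^r\rho'/\Lambda\le(\rho(r)-\rho(r_-))/j$ throughout each component. Since $\Lambda>j$ elsewhere, the function $A(r)=j^2\int_0^r\rho'/\Lambda$ satisfies $0<A<j\rho$ for all $r>0$. Minimizing \eqref{Lam} in $P$ and integrating by parts,
\[
Q_j\ge\int\Big[r\rho\varphi'^2+2A\varphi\varphi'+\frac{j^2\rho}r\varphi^2\Big]dr\ge\int\frac{j^2\rho^2-A^2}{r\rho}\varphi^2dr .
\]
So $Q_j\ge0$, and a null vector has $q=0$. Its Euler--Lagrange equation then gives $p=0$. \qed

\end{document}
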